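# Weyl sums on curved hypersurfaces and small cubes: the Demeter–Langowski conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Weyl sums of degree $d$ with arbitrary coefficients have square-root cancellation in $L^{d(d-1)}$ on every hypersurface with nonvanishing Gaussian curvature. Demeter and Langowski conjectured this and proved it for $d=2,3$. We also find the sharp $\ell^2\to L^p$ bound on cubes of every size, which proves a conjecture of Brandes, Chen and Shparlinski. Finally, we prove Wooley's extended main conjecture for cubes.

## 1. Results

Let $d\ge2$, $e(t)=e^{2\pi it}$, and
$$S(x)=\sum_{n=1}^N a_n\,e(x_1n+\dots+x_dn^d).$$
Write $S_M$ for the same sum taken over $M\le n<2M$. The notation $X\lessapprox Y$ means $X\le C_\epsilon N^\epsilon Y$ for every $\epsilon>0$. Translations of $x$ can be absorbed into the coefficients, so every bound below also holds on translates of the stated domain.

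### Hypersurfaces

**Theorem 1.** *Let $\mathcal M\subset\mathbb R^d$ be a compact piece of a $C^2$ hypersurface with nonvanishing Gaussian curvature, with surface measure $\sigma$. For all $p>0$,*
$$\int_{\mathcal M}|S|^p\,d\sigma\lessapprox\big(1+N^{(p-d(d-1))/2}\big)\|a\|_2^p .$$

This is Conjecture 1.1 of Demeter and Langowski [DL], who showed that the exponent $d(d-1)$ is optimal. They proved the conjecture for $d=2,3$. For larger $d$ they obtained square-root cancellation in these ranges:

- $p\le10$ when $d=4$;
- $p\le18$ when $d=5$, in a weaker $\ell^9$ form;
- $p\le(d^2-1)/2$ for odd $d$, and $p\le(d^2-4)/2$ for even $d$.

Their method uses only the decay of $\widehat\sigma$. It therefore cannot pass $\rho_d=\lceil3d^2/4\rceil-1$, which is smaller than $d(d-1)$ for $d\ge4$.

### Cubes

**Theorem 2.** *For all $p>0$ and $0<\delta\le1$,*
$$\int_{[0,\delta]^d}|S|^p\,dx\lessapprox\|a\|_2^p\max_{1\le M\le N}M^{p/2}\prod_{j=1}^d\min(\delta,M^{-j}).$$

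The sequences $a=1_{[1,M]}$ show that this is sharp for all parameters. Theorem 2 implies the conjecture of Brandes, Chen and Shparlinski [BCS, Conjecture 2.4]: for $0\le\alpha\le d$,
$$\int_{[0,\delta]^d}|S|^p\lessapprox\delta^{d-\alpha}\big(1+N^{p/2-s_d(\alpha)}\big)\|a\|_2^p,\qquad s_d(\alpha)=\frac{\alpha(2d-\alpha+1)-\{\alpha\}(1-\{\alpha\})}2.\tag{1}$$
The case $\alpha=(d-1)/2$ is [DL, Conjecture 1.3]. It was known for $d\le3$, and in weaker forms for $d=4,5$. By [DL, Proposition 2.2], it also gives their Conjecture 1.2 on measures with Fourier decay whenever $4\nmid d$.

For bounded coefficients more is true. Put $D=d(d+1)/2$.

**Theorem 3.** *Let $|a_n|\le1$, $p>0$ and $0<\delta\le1$.*

*(i) If $p\ge D+1$ or $\delta^d\ge N^{-(D-1)/2}$, then*
$$\int_{[0,\delta]^d}|S|^p\lessapprox\delta^dN^{p/2}+N^{p-D}.$$

*(ii) If $d\ge3$ and $\delta\ge N^{13/6-d}$, then*
$$\int_{[0,\delta]^d}|S_N|^p\lessapprox\delta^dN^{p/2}+N^p\prod_{j=1}^d\min(\delta,N^{-j}).$$

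Random signs and $a_n=1$ show that (ii) is sharp.

For cubes, Wooley's conjectures [W, Conjectures 8.1, 8.2] predict (i) for $a_n=1$ when $p\ge D+2$ or $\delta^d\ge N^{1-D/2}$; see [BCS, Conjecture 2.1]. Thus (i) proves them for all cubes, in a slightly larger range. We do not treat the general measurable sets that Wooley allows.

Partial results for cubes are in [BCS], for example $d=3$, $p\le6$, $\delta\ge N^{-1/3}$. Boxes whose last side alone is short were settled in [DGW, GM, MO] for $d\le3$, and by Jeong and Oh [JO] for $d\ge4$. Oh and Yeon [OY] treated a short penultimate side. Boxes with two short sides in degree four were treated in [B, D, G]. The recent preprint [Q] also concerns degree four. I have not been able to compare its statements with mine, and claim no priority over it when $d=4$.

### The main estimate

All three theorems follow from the next one. Fix integers $1\le d_1<\dots<d_k\le d$ and lengths $0<L_j\le N^j$. Put $P=k(k+1)$, and let $\mathcal A_p$ be the average of
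$$\Big|\sum_{N\le n<2N}a_n\,e\Big(\sum_{j=1}^kz_j(n/N)^{d_j}\Big)\Big|^p$$
over $z\in\prod_j[0,L_j]$. For $R\ge1$ set
$$L_j(R)=\min\big(N^j,\max(L_j,R)\big),\qquad W(R)=\prod_{j=1}^kL_j(R).$$

**Theorem 4.** *(a) If $L_j=N^j$ for all $j$, then $\mathcal A_P\lessapprox\|a\|_2^P$.*

*(b) Let $k\ge2$, $|a_n|\le1$, $P/2+1\le p\le P$ and $\beta=(P-p)/2$. Then*
$$\mathcal A_p\lessapprox N^{p/2}\sup_{R\ge1}R^{-\beta/k}\,\frac{W(R)}{W(1)}.$$

### Method

Glidewell's proof [G] of a continuum of estimates in degree four uses all four variables in a local step, then freezes one and does the global step in dimension three. Theorem 1 is likewise locally $d$-dimensional and globally $(d-1)$-dimensional. The proof of Theorem 4(b) follows Glidewell's scheme, which builds on [GMW, GM, MO]: prune, stop at a scale where the square function is high-frequency, apply multilinear restriction locally, and decouple the resulting cone.

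The main new ingredient, Lemma 6, lets the frozen variables change with the scale. On a short arc, a short range of the coefficient of $t^{d_j}$ can be exchanged for a full period of the coefficient of $t^j$. This is related to Bourgain's change of variables [B], discussed in [D, G]. We also use an iteration in the style of [PS] and a weighted form of the refined decoupling of [GIOW].

The only deep input is the Bourgain–Demeter–Guth theorem, in its standard local form.

**Decoupling theorem** [BDG; GLYZ]. *Let $\gamma_\ell(x)=(x,\dots,x^\ell)$ and $q=\ell(\ell+1)$. Let $F_1,\dots,F_K$ be finite exponential sums on $\mathbb R^\ell$, where the frequencies of $F_i$ lie within $O(K^{-\ell})$ of $\gamma_\ell([\frac{i-1}K,\frac iK])$. For all $\eta>0$ and all large $A$,*
$$\int_{|z|\le K^\ell}\Big|\sum_iF_i\Big|^q\le C_{\eta,A}K^\eta\Big(\sum_i\Big(\int|F_i|^q(1+|z|/K^\ell)^{-A}\,dz\Big)^{2/q}\Big)^{q/2}.$$

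For $\ell=1$ this is Plancherel's theorem. Theorems 1 and 2 need only Sections 2–4.

## 2. Exchanging monomials

In Sections 2, 3 and 5, the constants in $\lesssim$ and $O(\cdot)$ depend only on $d$ unless indicated.

Identify $y\in\mathbb R^d$ with the polynomial $y(t)=y_1t+\dots+y_dt^d$. Frequencies are linear functionals $\xi$ of $y$. Intervals are half-open dyadic subintervals of $[1,2)$, and $t_I$ is the left endpoint of $I$. Put
$$f_I(y)=\sum_{n/N\in I}a_n\,e(y(n/N)),\qquad f=f_{[1,2)}.$$
These functions are *periodic*, meaning invariant under $y\mapsto y+N^jt^j$ for each $j$.

**Jets.** For distinct $m_1,\dots,m_k\in\{1,\dots,d\}$, the determinant of $(\partial_t^it^{m_j})_{1\le i,j\le k}$ is a power of $t$ times $\prod_jm_j\prod_{i<j}(m_j-m_i)$. Its modulus is therefore comparable to $1$ on $[1,2]$. Hence, for any interval $I$, the span of any $k$ distinct monomials contains $v_1,\dots,v_k$ with
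$$|v_j|\lesssim1,\qquad v_j'(t)=j(t-t_I)^{j-1}+O(|t-t_I|^k)\quad(1\le t\le2).\tag{2}$$
If $|I|=\rho$, the curve $\Gamma(x)=\big(\rho^{-j}v_j(t_I+\rho x)\big)_{j\le k}$ satisfies
$$\Gamma'=\gamma_k'+O(\rho)\quad\text{on }[0,1].\tag{3}$$

**Weights.** Define the norms
$$\|y\|_{I,h}=h\sup_I|y'|,\qquad\|y\|_I=\|y\|_{I,|I|}.$$
Let $\omega_{I,h}$ be the multiple of $(1+\|y\|_{I,h})^{-d^2}$ with integral one, and put $\omega_I=\omega_{I,|I|}$.

Fix one of these norms, with weight $\omega$. Call $B>0$ *tempered* if $B(y+z)\le(1+\|z\|)^{O(1)}B(y)$. Sums of tempered functions are tempered. So are fixed products and real powers of them, and so is $G*\omega$ for nonzero $G\ge0$.

Suppose the frequencies of an exponential sum $F$ satisfy $|\xi(y)-\xi_0(y)|\lesssim\|y\|$ for some $\xi_0$. Then $F=F*\phi$ for a modulated Schwartz kernel $\phi$ adapted to the unit ball of the norm. Hölder's inequality gives, for tempered $B$ and $1\le s\lesssim1$,
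$$|F|^sB\lesssim(|F|^sB)*\omega.\tag{4}$$

We also need
$$\omega_\tau*\omega_\kappa\lesssim\omega_\tau\qquad(\tau\subset\kappa).\tag{5}$$
This is clear at points with $\|y\|_\tau\le1$, so let $\|y\|_\tau>1$. If $\|z\|_\tau\le\|y\|_\tau/2$, then $\omega_\tau(y-z)\lesssim\omega_\tau(y)$. For all other $z$ we have $\omega_\kappa(z)\lesssim\omega_\tau(y)$. Indeed, with $c=|\kappa|/|\tau|$, we have $\|z\|_\kappa\ge c\|z\|_\tau$ and $\omega_\kappa(0)=c^D\omega_\tau(0)$, while $D\le d^2$. Integrating in $z$ proves (5).

**Brackets.** For $R\ge1$ put
$$g_j^R=\begin{cases}t^j,&N^j<R,\\ t^{d_j},&N^j\ge R.\end{cases}$$
Since $d_j\ge j$, these $k$ monomials are distinct. Let $V_R$ be their span. For bounded periodic Borel functions $G\ge0$ define
$$[G]_R=\sup_y\int_{\prod_j[0,L_j(R)]}G\Big(y+\sum_jz_jg_j^R\Big)\,dz.$$
The bracket is monotone, subadditive and translation invariant, and $[1]_R=W(R)\le N^{P/2}$. For every finite positive measure $\nu$,
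$$[G*\nu]_R\le\nu(\mathbb R^d)\,[G]_R.\tag{6}$$

**Lemma 5.** *If $\nu$ is a probability measure on $\{v\in V_R:|v|\lesssim R\}$, then $[G]_R\lesssim[G*\nu]_R$.*

*Proof.* Each $z_j$ runs either over a full period or over an interval of length at least $R$. Enlarge the intervals of the second kind by $O(R)$. For each $v$ in the support of $\nu$, the integral of $G$ over the original box is at most that of $G(\cdot-v)$ over the enlarged box. Average in $v$, and cover the enlarged box by $O(1)$ translates of the original. ∎

**Lemma 6 (exchange).** *If $1\le R\le R'\le(h|I|^k)^{-1}$, then $[G*\omega_{I,h}]_R\lesssim[G]_{R'}$.*

*Proof.* Put $\widetilde G=G*\omega_{I,h}$. First enlarge the sides of the box to $L_j(R')$. We then treat the indices $i$ with $R\le N^i<R'$ in increasing order, replacing $t^{d_i}$ by $t^i$.

At stage $i$ the monomials are $t,\dots,t^{i-1},t^{d_i},\dots,t^{d_k}$. The $j$th side equals $N^j$ for $j\le i$ and is at least $N^i$ for $j>i$. By the determinant computation above,
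$$t^{d_i}=\sum_{j\le i}c_jt^j+\sum_{j>i}c_jt^{d_j}+w(t),\qquad w'(t_I)=\dots=w^{(k)}(t_I)=0,$$
with all $|c_j|\lesssim1$. By Cramer's rule, $c_i$ is a ratio of two such determinants, so $|c_i|\sim1$.

For $0\le z_i\le N^i$ we have $\|z_iw\|_{I,h}\lesssim N^ih|I|^k\le1$. Deleting $z_iw$ from the argument therefore changes $\widetilde G$ by a bounded factor.

Now fix $z_i$ and take $z_j+c_jz_i$ as a new variable for each $j\ne i$. For $j<i$ nothing changes, because $z_j$ runs over a full period. For $j>i$ the new variable stays in a fixed interval of length $O(L_j(R'))$. Finally take $c_iz_i$ as a new variable, and cover the resulting domain by $O(1)$ boxes. This completes stage $i$.

After at most $k$ stages we have $[\widetilde G]_R\lesssim[\widetilde G]_{R'}\le[G]_{R'}$. ∎

By (4) and Lemma 6, for $1\le p\le P$,
$$[|f_I|^p]_R\lesssim[|f_I|^p]_{R'}\qquad(1\le R\le R'\le|I|^{-k-1}).\tag{7}$$

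By (4), $|f|^p$ is dominated by $|f|^p*\omega_{[1,2)}$, which varies by a bounded factor on unit balls. So sides $L_j<1$ may be lengthened to $1$ in the average, and $\mathcal A_p\lesssim[|f|^p]_1/W(1)$. With (7), this gives for any fixed dyadic $\rho_0$
$$\mathcal A_p\lesssim_{\rho_0}W(1)^{-1}\max_{|I|=\rho_0}[|f_I|^p]_{\rho_0^{-k}}.\tag{8}$$

## 3. Proof of Theorem 4(a)

Fix $\eta>0$ and a large power of two $K$. The *children* of an interval are its $K$ subintervals of equal length.

Let $|I|=\rho\le K^{-k}$ and $R=(K/\rho)^k$, so that $R\le\rho^{-k-1}$. Choose $v_j\in V_R$ as in (2), and put $v(z)=\sum_jz_j\rho^{-j}v_j$. Then $|v(z)|\lesssim R$ for $|z|\le K^k$.

By (3), after a common modulation, the frequencies of $z\mapsto f_I(y+v(z))$ lie within $O(K^{-k})$ of the corresponding points of $\gamma_k$. The decoupling theorem gives the pointwise bound
$$|f_I|^P*\nu\le C_\eta K^\eta\Big(\sum_{I'}\big(|f_{I'}|^P*\nu'\big)^{2/P}\Big)^{P/2}.$$
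Here $I'$ runs over the children of $I$, $\nu$ is as in Lemma 5, and $\nu'$ has mass $O(1)$. Apply (7), Lemma 5, Minkowski's inequality and (6) to get
$$[|f_I|^P]_{|I|^{-k}}\le C_\eta'K^\eta\Big(\sum_{I'}[|f_{I'}|^P]_{|I'|^{-k}}^{2/P}\Big)^{P/2}.$$

Choose $K$ with $C_\eta'\le K^\eta$, and iterate until the intervals have length at most $1/N$. The total loss is at most $(KN)^{2\eta}$. Each final interval contains at most one point $n/N$, and its bracket is then at most $|a_n|^PN^{P/2}$. Since $W(1)=N^{P/2}$, (8) finishes the proof. ∎

## 4. Proofs of Theorems 1 and 2

Normalize $\|a\|_2=1$ and put $a_n=0$ for $n>N$. At a logarithmic cost, it suffices to estimate $S_M$ for each power of two $M\le N$. Note that $|S_M|\le M^{1/2}$.

Let $0\le l\le d-1$ and $k=d-l$. Apply Theorem 4(a) with $d_j=l+j$ and $z_j=M^{l+j}x_{l+j}$. Uniformly in $x_1,\dots,x_l$, we obtain
$$M^{lk}\int_{[0,M^{-l}]^k}|S_M|^{k(k+1)}\,dx_{l+1}\cdots dx_d\lessapprox1.\tag{9}$$

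### Proof of Theorem 1

By Hölder's inequality and the trivial bound, we may take $p=d(d-1)$. Constants may now depend on $\mathcal M$, and we may assume that $M$ is large. After passing to finitely many patches, the unit normal $\mathbf n$ is bi-Lipschitz and
$$|\mathbf n(x)\cdot(x'-x)|\lesssim|x'-x|^2\qquad(x,x'\in\mathcal M).\tag{10}$$

Tile $\mathbb R^d$ by cubes $B$ of side $1/M$. Tile each $B$ by boxes $T$ of size $M^{-1}\times\dots\times M^{-d}$. Local constancy (4), followed by (9) with $l=1$, gives
$$\sum_{T\subset B}|T|\sup_T|S_M|^p\lesssim\sup_z\int_{B+z}|S_M|^p\lessapprox M^{-d}.\tag{11}$$

For each $B$ meeting $\mathcal M$, choose $x_B\in B\cap\mathcal M$. Fix a large constant $C$. Let $m$ be the least index with $|\mathbf n_m(x_B)|\ge C/M$, and let $\delta$ be dyadic with $\delta\le|\mathbf n_m(x_B)|<2\delta$. Call $(m,\delta)$ the *type* of $B$. There are $O(\log M)$ types.

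*The contribution of one cube.* On $B\cap\mathcal M$ we have $|\mathbf n_m|\ge\delta/2$. Projection along the $m$th axis is injective on this set, since two points with the same projection would give $\delta\lesssim1/M$ by (10), which is false for large $C$. The area formula then gives $\sigma(T)\lesssim\delta^{-1}M^m|T|$ for $T\subset B$. By (11),
$$\int_{B\cap\mathcal M}|S_M|^p\,d\sigma\lessapprox\delta^{-1}M^{m-d}.\tag{12}$$

*The number of cubes.* For cubes of type $(m,\delta)$, the vectors $\mathbf n(x_B)$ lie in
$$\{\mathbf n\in\mathbb S^{d-1}:\ |\mathbf n_j|\le C/M\text{ for }j<m,\ \ |\mathbf n_m|\le2\delta\}.$$
Split this set according to an index $i\ge m$ with $|\mathbf n_i|\ge d^{-1/2}$ and the sign of $\mathbf n_i$. Each part is a Lipschitz graph over the other coordinates.

- If $i>m$, the part is covered by $O(\delta M\cdot M^{d-m-1})$ balls of radius $1/M$.
- If $i=m$, then $\delta\sim1$ and $O(M^{d-m})$ balls suffice.

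Since $\mathbf n$ is bi-Lipschitz, each ball accounts for $O(1)$ cubes. So there are $O(\delta M^{d-m})$ cubes of type $(m,\delta)$. Multiply by (12) and sum over the types. ∎

### Proof of Theorem 2

Let $A_p$ be the average of $|S_M|^p$ over $[0,\delta]^d$, and put
$$\mathcal K(M)=M^{p/2}\prod_j\min(1,M^{-j}/\delta).$$
We show that $A_p\lessapprox\max_{1\le M'\le M}\mathcal K(M')$.

If $\delta\le M^{-d}$, this is the trivial bound. Otherwise write $\delta=M^{-l-\theta}$ with an integer $0\le l\le d-1$ and $0\le\theta<1$, and let $k=d-l$. Then
$$A_{k(k+1)}\lessapprox M^{k\theta},\qquad A_{k(k-1)}\lessapprox1.$$
For the first bound, enlarge the last $k$ sides to $M^{-l}$ and use (9). For the second, cover by cubes of side $M^{-l-1}$ and use (9) with $l+1$; it is trivial if $k=1$.

If $p\le k(k-1)$, we get $A_p\lessapprox1=\mathcal K(1)$. If $p\ge k(k+1)$, we get $A_p\lessapprox M^{k\theta+(p-k(k+1))/2}=\mathcal K(M)$. In between, put $M'=\delta^{-1/(l+1)}\in[M^\theta,M]$. Hölder's inequality gives
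$$A_p\lessapprox M^{\theta(p-k(k-1))/2}\le(M')^{(p-k(k-1))/2}=\mathcal K(M').\qquad∎$$

To deduce (1), let $\theta_j=\min(1,\max(0,\alpha-d+j))$. Then $\sum_j\theta_j=\alpha$ and $\sum_jj\theta_j=s_d(\alpha)$. Now use $\min(\delta,M^{-j})\le\delta^{1-\theta_j}M^{-j\theta_j}$ in Theorem 2.

## 5. Proof of Theorem 4(b)

Put $q=k(k-1)$, so that $P=q+2k$. The hypotheses give $\beta\le(P-2)/4$, and hence
$$\beta\le p/2-1,\qquad\beta\le q/2.\tag{13}$$

Fix a small $\epsilon>0$ and let $\eta=\epsilon^2$. Choose a power of two $K$ large in terms of $\eta$, and then a power of two $\Delta$ large in terms of $K$ and $\eta$. Put $\rho_0=\Delta^{-k-1}$, and assume that $N$ is large. Write $A\preceq B$ for $A\le C_\epsilon N^{O(\eta)}B$.

For dyadic $\rho\in[(\Delta N)^{-1},\rho_0]$ define
$$X(\rho)=\rho^\beta(N\rho)^{-p/2}\max_{|I|=\rho}[|f_I|^p]_{\rho^{-k}},\qquad Y=\sup_{R\ge1}R^{-\beta/k}W(R).$$
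Let $X^*(s)=\max_{\rho\le s}X(\rho)$, with an empty maximum equal to zero. By (8), it suffices to show that $X^*(\rho_0)\lesssim_\epsilon N^{O(\epsilon)}Y$. For $\rho\le1/N$ we have $|f_I|\le1$, so $X(\rho)\lesssim_\epsilon Y$.

**Proposition 7.** *Let $|I|=\rho\in(1/N,\rho_0]$ and $M=N\rho$. Let $I_1,\dots,I_k$ be distinct, pairwise nonadjacent children of $I$. Suppose $\mu=\lambda^2/M\ge N^{2\epsilon}$, and put $U=\{y:\min_i|f_{I_i}(y)|>\lambda\}$. Then*
$$[1_U]_{\rho^{-k}}\preceq\mu^{-p/2}\rho^{-\beta}\big(Y+X^*(N^{-\epsilon}\rho)\big).$$

Steps 1–5 prove the proposition, and Step 6 deduces the theorem.

### Step 1. Pruning

Let $T>0$, to be chosen in Step 2, and put $\Phi(s)=\min(s^2,Ts)$.

For $\tau\subset I$, the frequencies of $f_\tau$ satisfy $|\xi(y)-y(t_\tau)|\le\|y\|_\tau$. Choose a kernel $\phi_\tau$ with $f_\tau*\phi_\tau=f_\tau$, with $|\phi_\tau|\lesssim\omega_\tau$, and with Fourier support in the set
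$$|\xi(y)-y(t_\tau)|\lesssim\|y\|_\tau\quad\text{for all }y.\tag{14}$$
Define
$$u_\tau=(f_\tau1_{|f_\tau|\le T})*\phi_\tau,\qquad b_\tau=N|\tau|+\Phi(|f_\tau|)*\omega_\tau,\qquad E_h=\sum_{\tau\subset I,\ |\tau|=h}b_\tau .$$
Then $u_\tau$ is a periodic exponential sum whose frequencies satisfy (14), and $b_\tau$ is tempered for $\|\cdot\|_\tau$. The definitions and Cauchy–Schwarz give
$$|u_\tau|^2+T|f_\tau-u_\tau|\lesssim b_\tau,\qquad|u_\tau|\lesssim\min(T,\,|f_\tau|*\omega_\tau).\tag{15}$$

For $K^k\le m\le\Delta$ and $J\subset I$ with $|J|\ge\Delta h$, define the high-frequency pieces
$$F_J^{h,m}=\sum_{\kappa\subset J,\ |\kappa|=\Delta h}\ \ \sum_{|\tau|=h:\ \tau,\,\tau+mh\subset\kappa}(u_{\tau+mh}\overline{u_\tau})*\omega_\kappa .$$

Since $\Phi(|a+b|)\le4|a|^2+2T|b|$, we have
$$\Phi(|f_\kappa|)\le4\Big|\sum_{\tau\subset\kappa}u_\tau\Big|^2+2T\sum_{\tau\subset\kappa}|f_\tau-u_\tau|.$$
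Expand the square. By (15), the pairs with shift less than $K^kh$, together with the last sum, contribute $O(K^k)\sum_{\tau\subset\kappa}b_\tau$. Convolve with $\omega_\kappa$, use (5), and sum over $\kappa$. This gives
$$E_{\Delta h}\le C_KE_h+8\sum_{K^k\le m\le\Delta}|F_I^{h,m}|,\tag{16}$$
where $C_K\ge1$ is independent of $\Delta$ and $T$.

### Step 2. The stopping time

Let $h_j=\rho\Delta^{-j}$, and let $j_*\ge1$ be the first index with $h_{j_*}\le1/N$. Then $\Delta^{j_*}\le N$ and $E_{h_{j_*}}\le3M$. Put
$$Q_j=3M(2C_K)^{j_*-j}.$$
For $\Delta$ large we have $Q_0\le3N^\eta M$. Set $T=CQ_0/\lambda$, with $C$ large in terms of $d$.

Given $y\in U$, take the least $j\ge1$ with $E_{h_j}(y)\le Q_j$. Write $h=h_j$ and $r=\rho/h$. By (15), $\sum_{|\tau|=h}|f_\tau-u_\tau|(y)\le\lambda/2$. Therefore
$$E_h(y)\le Q_0,\qquad\Big|\sum_{\tau\subset I_i,\ |\tau|=h}u_\tau(y)\Big|\ge\lambda/2\quad(1\le i\le k).\tag{17}$$
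Cauchy–Schwarz and (15) now give $\lambda^2\lesssim rQ_0$. Hence
$$\mu\lesssim N^\eta r,\qquad N^\epsilon\le r\le N.\tag{18}$$
In particular $j\ge2$, so $E_{\Delta h}(y)>2C_KQ_j$ by minimality. By (16), there is an $m$ with
$$|F_I^{h,m}(y)|\gtrsim M/\Delta.\tag{19}$$

There are $O_\Delta(\log N)$ pairs $(h,m)$. Fix one satisfying (18). It suffices to bound $[1_{U'}]_{\rho^{-k}}$, where $U'$ is the periodic set on which (17) and (19) hold. From now on $|\tau|=h$, $H=mh$ and $F_J=F_J^{h,m}$.

### Step 3. Local multilinear restriction

Put $\tilde f_\kappa=\sum_{\tau\subset\kappa}u_\tau$. For dyadic $s\in[h,\rho/K]$ let
$$\Pi_s=\prod_{i=1}^k\ \sum_{\kappa\subset I_i,\ |\kappa|=s}|\tilde f_\kappa|^2,\qquad R(s)=(s\rho^{k-1})^{-1}.$$
We claim that every periodic $\chi$ that is tempered for $\|\cdot\|_{I,h}$ satisfies
$$[\Pi_{\rho/K}\chi]_{\rho^{-k}}\preceq[E_h^k\chi]_{R(h)}.\tag{20}$$

Let $s'=\max(h,s/\Delta)$. Each term of $\Pi_s$ has the form $|\prod_i\tilde f_{\kappa_i}|^2$, and by (14) we may apply (4) to it with the norm $\|\cdot\|_{I,s}$. Also $R(s')\le(s\rho^k)^{-1}$. So Lemma 6 gives
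$$[\Pi_s\chi]_R\lesssim[\Pi_s\chi]_{R(s')}\qquad(1\le R\le R(s')).$$

Choose $v_j\in V_{R(s')}$ as in (2), and put $v(z)=(\rho/s')\sum_jz_j\rho^{-j}v_j$. Then
$$|v(z)|\lesssim R(s')|z|,\qquad\|v(z)\|_{I,s'}\lesssim|z|.$$
For $|\kappa|=s'$, the frequencies of $z\mapsto\tilde f_\kappa(y+v(z))$ lie within $O(1)$ of $(\rho/s')\Gamma(x_\kappa)$, where $x_\kappa=(t_\kappa-t_I)/\rho$.

If $x_i,x_i'\in(I_i-t_I)/\rho$, then
$$\Big|\sum_i\big(\Gamma(x_i)-\Gamma(x_i')\big)\Big|\gtrsim_K\max_i|x_i-x_i'|.$$
Indeed, the $i$th summand is $x_i-x_i'$ times an average of $\Gamma'$. By (3) and Vandermonde's formula, the determinant of these averages has modulus $\gtrsim_K1$.

So the frequency sets of the products $\prod_i\tilde f_{\kappa_i}$ with $|\kappa_i|=s'$ lie in balls of radius $O(1)$ with overlap $O_K(1)$. Take a Schwartz function $\psi$ with compact Fourier support and $|\psi|\ge1$ on the unit ball. Plancherel's theorem, applied to each term of $\Pi_s$, gives
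$$\int_{|z|\le1}\Pi_s(y+v(z))\,dz\lesssim_K\int\Pi_{s'}(y+v(z))\,|\psi(z)|^2\,dz.$$

We may insert $\chi(y+v(z))$ on both sides at the cost of a factor $(1+|z|)^{O(1)}$ on the right. Lemma 5 and (6) then yield
$$[\Pi_s\chi]_R\lesssim_K[\Pi_{s'}\chi]_{R(s')}\qquad(1\le R\le R(s')).$$
Starting from $s=\rho/K$, we reach $h$ in at most $\log_\Delta N$ steps. For $\Delta$ large the total loss is at most $N^\eta$. Since $\Pi_h\lesssim E_h^k$ by (15), this proves (20).

### Step 4. Decoupling the high part

Put
$$B_J=\sum_{\tau\subset J}b_\tau,\qquad G_J=|F_J|^qB_J^{1-q/2},\qquad R_J=(h|J|^{k-1})^{-1}.$$
Thus $B_I=E_h$ and $R_I=R(h)$. We claim that
$$[G_I]_{R_I}\preceq\sum_{\tau\subset I}[|u_\tau|^{q+2}]_{h^{-k}}.\tag{21}$$

By (14), each frequency of $F_J$ has the form
$$\xi(y)=y(t_\tau+H)-y(t_\tau)+O(\|y\|_{J,h}).\tag{22}$$
In particular $|\xi(y)|\lesssim\|y\|_{J,H}$. The function $B_J$ is tempered for $\|\cdot\|_{J,h}$, and hence for $\|\cdot\|_{J,H}$. So (4) gives
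$$G_J\lesssim G_J*\omega_{J,H}.\tag{23}$$

Suppose $s=|J|\ge K^k\Delta h$, and let $R'=K^{k-1}R_J$. This equals $R_{J'}$ for each child $J'$ of $J$. Since $s\le\rho_0$, we have $R'\le(Hs^k)^{-1}$. So (23) and Lemma 6 give $[G_J]_{R_J}\lesssim[G_J]_{R'}$.

Choose $v_j\in V_{R'}$ as in (2), based at $t_J$, and put
$$v(z)=\sum_{j=1}^{k-1}\frac{z_j\,v_{j+1}}{(j+1)Hs^j}\qquad(z\in\mathbb R^{k-1}).$$
Then $|v(z)|\lesssim R_J|z|$ and $\|v(z)\|_{J,h}\lesssim|z|/m\le|z|/K^k$. By (2) and (22), the frequencies of $z\mapsto F_J(y+v(z))$ have the form
$$\gamma_{k-1}\Big(\frac{t_\tau-t_J}s\Big)+O\Big(s+\frac Hs+\frac1m\Big).$$
The error is $O(K^{-k})$, so the decoupling theorem with $\ell=k-1$ applies to $F_J=\sum_{J'}F_{J'}$.

Follow it with Hölder's inequality in the form
$$\Big(\sum_{J'}A_{J'}^{2/q}\Big)^{q/2}\le B_J(y)^{q/2-1}\sum_{J'}A_{J'}\,B_{J'}(y)^{1-q/2},$$
where $A_{J'}$ is the weighted integral of $|F_{J'}(y+v(z))|^q$.

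Replacing $y$ by $y+v(z)$ in $B_J$ or $B_{J'}$ costs a factor $\lesssim(1+|z|/K^k)^{O(1)}$. This factor is bounded on $|z|\le K^{k-1}$ and is absorbed by the weight elsewhere. Lemma 5 and (6) therefore give, for $K$ large,
$$[G_J]_{R_J}\le C_\eta K^\eta\sum_{J'}[G_{J'}]_{R_{J'}}\le K^{2\eta}\sum_{J'}[G_{J'}]_{R_{J'}}.$$

Iterate until $\Delta h\le|J|<K^k\Delta h$. The total loss is at most $N^{2\eta}$. By (15) and (5), $|F_J|\lesssim B_J$. Hence, for these final intervals,
$$G_J\lesssim|F_J|^{q/2+1}\lesssim_\Delta\sum_{\kappa\subset J,\ |\kappa|=\Delta h}\ \sum_{\tau\subset\kappa}|u_\tau|^{q+2}*\omega_\kappa .$$
Since $R_J\le h^{-k}\le(\Delta h)^{-k-1}$, one more use of Lemma 6 proves (21).

### Step 5. Combining the estimates

Take $\chi=E_h^{-k}\,(G_I*\omega_{I,h})$. This is tempered for $\|\cdot\|_{I,h}$ unless $G_I\equiv0$, in which case $U'$ is empty. By (17), (19), (23) and $\omega_{I,H}\le\Delta^d\omega_{I,h}$,
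$$\mu^kM^{q/2+1}1_{U'}\preceq\Pi_{\rho/K}\chi .$$
Now (20), (6) and (21) give
$$\mu^kM^{q/2+1}[1_{U'}]_{\rho^{-k}}\preceq\sum_{\tau\subset I}[|u_\tau|^{q+2}]_{h^{-k}}.\tag{24}$$

Let $p_*=\min(p,q+2)$. We have $T^2\preceq M/\mu$, $Nh=M/r$, and
$$|f_\tau|^{p_*}\le(Nh)^{p_*/2}\big(1+(Nh)^{-p/2}|f_\tau|^p\big).$$
The second bound in (15) therefore gives
$$[|u_\tau|^{q+2}]_{h^{-k}}\preceq(M/\mu)^{(q+2-p_*)/2}\,(M/r)^{p_*/2}\,h^{-\beta}\big(Y+X(h)\big).$$
There are $r$ intervals $\tau$, so (24) becomes
$$[1_{U'}]_{\rho^{-k}}\preceq\mu^{-P/2}(\mu/r)^{p_*/2-1}h^{-\beta}\big(Y+X(h)\big).$$
By (13), $p_*/2-1\ge\beta$. By (18), we may therefore replace the exponent $p_*/2-1$ by $\beta$. Since $rh=\rho$, $P/2-\beta=p/2$ and $h\le N^{-\epsilon}\rho$, Proposition 7 follows.

### Step 6. Induction on scales

Let $|I|=\rho>1/N$. Let $\mathrm{Br}_I$ be the maximum of $\min_i|f_{I_i}|$ over the $k$-tuples in Proposition 7.

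At any point, at most $2k-2$ children satisfy $|f_{I'}|>\mathrm{Br}_I$. Otherwise $k$ of them would occupy positions of the same parity, and so be pairwise nonadjacent. Hence
$$|f_I|^p\lesssim\sum_{I'}|f_{I'}|^p+K^p\,\mathrm{Br}_I^p .$$

By (7), the first term contributes $O(K^{1+\beta-p/2})X(\rho/K)$ to $X(\rho)$, and this exponent of $K$ is nonpositive by (13). The values $\mathrm{Br}_I\le N^\epsilon(N\rho)^{1/2}$ contribute $O_K(N^{p\epsilon}Y)$. Proposition 7 handles the remaining $O(\log N)$ dyadic values. Thus
$$X(\rho)\le C_0X(\rho/K)+C_\epsilon N^{O(\eta)}\big(N^{p\epsilon}Y+X^*(N^{-\epsilon}\rho)\big),$$
where $C_0$ depends only on $d$.

We may assume $C_0\le K^\eta$. Iterating the first term down to scale $1/N$ gives
$$X^*(s)\preceq N^{p\epsilon}Y+X^*(N^{-\epsilon}s).$$
After $O(1/\epsilon)$ iterations of this inequality the last term vanishes. Since $\eta=\epsilon^2$, we conclude that $X^*(\rho_0)\lesssim_\epsilon N^{O(\epsilon)}Y$. ∎

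## 6. Proof of Theorem 3

Let $l\ge0$ be an integer with $k=d-l\ge2$, and let $\theta\ge0$. Take $d_j=l+j$ and $L_j=N^{j-\theta}$. For $x\ge0$,
$$\log_N\frac{W(N^x)}{W(1)}=\sum_{j=1}^k\big|[0,x]\cap[j-\theta,j]\big|\le\int_0^x\big(\lfloor\theta\rfloor+1_{\{t\}>1-\{\theta\}}\big)\,dt\le\theta x .$$
Apply Theorem 4(b) with $\beta=k\theta$, for fixed $x_1,\dots,x_l$. With $\delta=N^{-l-\theta}$ and $p_c=k(k+1)-2k\theta$, it gives
$$\int_{[0,\delta]^d}|S_N|^{p_c}\lessapprox\delta^dN^{p_c/2}\qquad\text{whenever }p_c\ge\tfrac12k(k+1)+1.\tag{25}$$

*Part (ii).* Write $\delta=N^{-l-\theta}$ with $0\le\theta<1$. The hypothesis says that either $k\ge4$, or $k=3$ and $\theta\le5/6$. In both cases (25) applies. The two terms in (ii) agree at $p=p_c$. Hölder's inequality gives the result for smaller $p$, and $|S_N|\le N$ gives it for larger $p$.

*Part (i).* First let $D+1\le p\le2D$. Take $l=0$ and $d\theta=D-p/2$. For $M\le N$, a cube of side $N^{-\theta}$ lies in a cube of side $M^{-\theta}$, on which (25) gives
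$$\int|S_M|^p\lessapprox M^{p-D}\le N^{p-D}.$$
Summing over dyadic $M$ gives $\int|S|^p\lessapprox N^{p-D}$ on every cube of side $N^{-\theta}$. The cube $[0,\delta]^d$ is covered by $O(1+\delta^dN^{D-p/2})$ of these, which proves (i) in this range.

The case $p>2D$ follows from $|S|\le N$. Finally, if $\delta^d\ge N^{-(D-1)/2}$, the term $\delta^dN^{p/2}$ dominates at $p=D+1$, and Hölder's inequality gives all smaller $p$. ∎
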